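\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sD}{\mathcal D}
\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sS}{\mathcal S}
\newcommand{\sW}{\mathcal W}
\newcommand{\sX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\oF}{\overline F}
\newcommand{\ord}{\mathrm{ord}}
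\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\newcommand{\step}[2]{\medskip\noindent\fbox{Step #1:} \emph{#2}}

\title[Non-uniruledness of orthogonal Shimura varieties]{Non-uniruledness of moduli of K3 surfaces and of orthogonal Shimura varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G17, 14G35, 14J28, 14M20}
\keywords{Uniruledness, moduli of K3 surfaces, Shimura varieties, Arakelov inequality}

\begin{document}

\begin{abstract}
We prove that for every prime $p\geq 23$ and every large enough $d$ prime to $p$, the moduli space of polarized K3 surfaces of degree $2d$ in characteristic $p$ is not uniruled. Inseparable unirulings are included, so the space is not unirational either. More generally, for fixed $n\geq 3$ and $p\geq n+4$, a good reduction of an orthogonal Shimura variety of dimension $n$ and of large enough volume is covered neither by rational nor by elliptic curves.

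The main ingredient is an Arakelov inequality in characteristic $p$. The height of a generically ordinary curve in a spin Shimura variety is not bounded in terms of its genus $\mathsf g$ and its number $s$ of cusps, even if the Kodaira--Spencer map is non-zero. We show that the curve nevertheless has a Hecke translate at $p$, with the same function field, of height at most $(p+1)(2\mathsf g-2+s)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\emph{Throughout, $p$ is an odd prime and $\bF$ is an algebraic closure of $\bF_p$. Unirulings and unirational parametrizations are allowed to be inseparable.}

Let $\mathsf M_{2d}$ be the coarse moduli space of primitively polarized K3 surfaces of degree $2d$. Over the complex numbers, one has the following:
\begin{equation}\label{eq:char0}
\text{$\mathsf M_{2d}$ is not uniruled if $d$ is large.}
\end{equation}
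Indeed, after work of Kond\=o \cite{Kon}, Gritsenko, Hulek and Sankaran proved that $\mathsf M_{2d}$ is of general type for $d>61$; see \cite{GHS1}. Ma \cite{Ma} extended this to finiteness theorems for orthogonal modular varieties that are not of general type.

In characteristic $p$, the space $\mathsf M_{2d}$ is still irreducible of dimension $19$ when $p\nmid d$; see \cite{MP1}. However, pluricanonical forms only obstruct separable unirulings. A surface of general type can have unirational good reductions, as Shioda's Fermat surfaces show \cite{Shi}. Thus \eqref{eq:char0} does not pass to the reduction, and it is a separate question whether the general K3 surface of large degree moves in a rational family in characteristic $p$.

We answer this question as part of a statement on all orthogonal Shimura varieties. Let $L$ be a quadratic lattice of signature $(n,2)$ and of discriminant prime to $p$, and let $K\subseteq \SO(L\otimes\widehat\bZ^p)$ be an open subgroup. Let $X(L,K)$ be the fiber over $\bF$ of the coarse canonical model of the Shimura variety of $\SO(L_\bQ)$ at level $\SO(L\otimes\bZ_p)K$. We write $\vol(L,K)$ for the least volume of a connected component of the complex Shimura variety. Precise definitions are in Section~\ref{sec:notation}. The group $K$ need not be neat.

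\begin{theorem}\label{thm:main}
For every integer $n\geq 3$ and every prime $p\geq n+4$, there is a constant $v(n,p)$ with the following property: If $\vol(L,K)\geq v(n,p)$, then no irreducible component of $X(L,K)$ is covered by curves of genus at most $1$. In particular, no component is uniruled.
\end{theorem}

For $n=19$ we obtain \eqref{eq:char0} in characteristic $p$. For $n=3$ we obtain its counterpart for abelian surfaces.

\begin{corollary}\label{cor:K3}\leavevmode
\begin{enumerate}[\rm(1)]
\item Let $p\geq 23$. For all large enough $d$ prime to $p$, the space $\mathsf M_{2d,\bF}$ is not uniruled, and hence it is not unirational.
\item Let $p\geq 7$. For all large enough $d$ prime to $p$, the same holds for the coarse moduli space of $(1,d)$-polarized abelian surfaces over $\bF$.
\end{enumerate}
These spaces are not covered by elliptic curves either.
\end{corollary}

We know of no earlier result excluding inseparable unirulings of these spaces for all large $d$ prime to $p$, for any $p$. Other hyperbolicity properties of moduli spaces in characteristic $p$ are studied in \cite{Ale}, which concerns subvarieties of log general type in Siegel varieties, and in \cite{Hyp}, which concerns $K$-trivial varieties. The curves in Theorem~\ref{thm:main} may meet the boundary and the orbifold locus arbitrarily often, so a logarithmic statement does not suffice for it.

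Our result has two limitations. The constant $v(n,p)$ depends on $p$, and we do not make it effective. Also, we do not treat primes of bad reduction, or the primes $p\leq n+3$, at which stabilizers can be wild. For K3 surfaces, this leaves open the cases $p\mid d$ and $p\leq 19$.

The central step of the proof is a height bound, which holds for all odd $p$. Let $x$ be a non-constant map from a smooth projective curve $C$ to a compactified spin Shimura variety of neat level, with image meeting the interior. Let $\lambda(x)$ be the degree of the tautological line bundle on $C$, and let $s$ be the number of points mapping to the boundary. In characteristic zero, the Arakelov inequality for the Kuga--Satake family reads
\[
\lambda(x)\leq 2g(C)-2+s;
\]
see \cite{Fal,Del2}. In characteristic $p$, no bound of this shape is possible, even when $dx\neq 0$. For example, if $L$ contains two hyperbolic planes, the Shimura variety receives a finite map from a product of modular curves. The graph of the $j$-th power of Frobenius has height proportional to $1+p^j$, while $g(C)$ and $s$ do not depend on $j$.

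The remedy is to move the curve by the Hecke correspondences at $p$. On the ordinary locus these produce the \emph{translates} of $x$; see Definition~\ref{def:translate}. A translate lies in the same Shimura variety, and its Kuga--Satake variety is $p$-power isogenous to that of $x$.

\begin{theorem}[Special case of Theorem~\ref{thm:arakelov}]\label{thm:arakelov_intro}
Let $S$ be the special fiber of a spin Shimura variety of dimension $n\geq 3$, whose level is neat and is hyperspecial at $p$. Let $C$ be a smooth projective curve over an algebraically closed field $k\supseteq\bF$, and let $x\in S(k(C))$ be ordinary and non-constant, with $s$ places of bad reduction. Then $x$ has a non-constant translate $x'\in S(k(C))$ such that
\[
\lambda(x')\leq (p+1)\bigl(2g(C)-2+s\bigr).
\]
\end{theorem}

Arakelov inequalities in characteristic $p$ are known for families of curves under additional hypotheses, such as a non-zero Kodaira--Spencer class \cite{Szp,LSZ} or a Hodge--Witt total space \cite{SX}. Closest to our method is the work of Yuan \cite{Yua}, who improves the Hodge bundle of an abelian variety by means of infinitesimal isogenies. We use this idea, together with the nefness of ordinary Hodge bundles from \cite{Ros}. Heights and Hodge bundles in isogeny classes are also studied in \cite{GLP,Pos}. For our application the isogenous variety has to stay in the given Shimura variety, and this constraint governs the proof.

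\subsection{Outline of the proof and plan of the article}

Write $X(L,K)=S/\Delta$, where $S$ is a spin Shimura variety of neat level. A curve of genus at most $1$ in $X(L,K)$ lifts to a curve $C$ in $S$. Call a point of $C$ bad if it maps to the boundary or to a point with non-trivial stabilizer in $\Delta$. By the Hurwitz formula, $2g(C)-2+s$ is at most a constant times the number of bad points. By Theorem~\ref{thm:arakelov_intro}, so is the height, after a suitable translation. On the other hand, a modular form whose multiplicity along the bad locus is large compared to its weight forces the height to be a large multiple of the number of bad points. Both bounds cannot hold for a curve through the generic point. This argument is carried out in Section~\ref{sec:proof}.

Section~\ref{sec:arakelov} proves the height bound, for a translate of minimal height. Serre--Tate theory attaches to the curve a tangent direction in $V\otimes\overline{k(C)}$, where $V$ is a self-dual quadratic $\bZ_p$-lattice. If the direction is not isotropic, the Kodaira--Spencer map has full rank and the classical argument applies. If it is isotropic but not defined over $\bF_p$, we compare it with its Frobenius twist. If it is isotropic and defined over $\bF_p$, it determines a neighbor of $V$ in the sense of Kneser, and hence a new translate. We then conclude either from minimality or by combining the Kodaira--Spencer maps of the two translates.

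Section~\ref{sec:forms} constructs the modular form over $\bC$ and reduces it modulo $p$. The input is the theorem of \cite{ABB} that in higher rank, a locally symmetric space of large volume has large injectivity radius at most of its points.

\section{Notation}\label{sec:notation}

The letter $k$ denotes an algebraically closed field containing $\bF$, and $\Fr$ is the absolute Frobenius. A variety $Y$ over $\bF$ is \emph{covered by curves of genus at most $1$} if there are a smooth projective family of connected curves of genus at most $1$ over a variety, and a dominant rational map from its total space to $Y$ that is non-constant on the generic fiber.

\subsection{The Shimura varieties}\label{ssec:shimura}

Let $L$ and $K$ be as in the introduction, with $n\geq 3$ and $p\geq n+4$. Set $G:=\GSpin(L_\bQ)$, and let $\nu\colon G\to\bG_m$ be the spinor similitude. Let $\widetilde K\subseteq G(\bA_f^p)$ be the preimage of $K$, and let $K_0\subseteq\widetilde K$ be the compact open subgroup on which $\nu$ takes values in $(\widehat\bZ^p)^\times$.

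Let $\ell$ be the least odd prime that is a primitive root modulo $p$. Consider the elements of $G(\bQ_\ell)$ that preserve $L\otimes\bZ_\ell$, act trivially on $L/\ell L$, and have $\nu\in 1+\ell\bZ_\ell$. They form a central extension of a pro-$\ell$ group by $\{\pm1\}$, so this group has a unique pro-$\ell$ subgroup $P_\ell$ of index $2$. Set
\[
K_1:=\{a\in K_0\mid a_\ell\in P_\ell\},\qquad \tau:=4(\ell-1)\,\bigl|\GL_{n+2}(\bF_\ell)\bigr|.
\]
The group $K_1$ is normal in $\widetilde K$. It is neat, because the eigenvalues of the elements of $P_\ell$ on the Clifford algebra are congruent to $1$ modulo $\ell$. The integer $\tau$ depends only on $n$ and $p$. It is prime to $p$, because $\ell$ has order $p-1>n+2$ modulo $p$.

Let $\sS$ be the smooth canonical model over $\bZ_{(p)}$ of the Shimura variety of $G$ at level $G(\bZ_p)K_1$; see \cite{Kis,MP2}. The group $\widetilde K$ acts on $\sS$ on the right. Let $\Delta$ be its image in $\Aut(\sS)$.

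\begin{lemma}\label{lem:Delta}
The group $\Delta$ is finite, and its exponent divides $\tau$. For $1\neq\delta\in\Delta$, the fixed scheme $\sS^\delta$ is smooth over $\bZ_{(p)}$ and nowhere dense in both fibers of $\sS$.
\end{lemma}

\begin{proof}
The central subgroup $\bZ_{(p)}^\times$ acts trivially, so $\Delta$ is a quotient of the finite group $\widetilde K/K_1\bZ_{(p)}^\times$. For $a\in\widetilde K$, write $\nu(a)=zw$ with $z\in\bZ_{(p)}^\times$ and $w\in(\widehat\bZ^p)^\times$. Then $a^2/z\in K_0$. As the order of $K_0/K_1$ divides $\tau/2$, the first assertion follows.

Since $\delta$ has order prime to $p$, its fixed scheme is smooth over $\bZ_{(p)}$. So it is enough to check nowhere density in characteristic zero. The derived group of $G$ is simply connected, and $\nu$ composed with the Hodge cocharacter is an isomorphism. By the reciprocity law for connected components \cite{Del1}, the smooth $\bQ$-scheme $\sS_\bQ$ is therefore connected, and hence irreducible. As $\delta\neq1$, its fixed locus is a proper closed subset.
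\end{proof}

We set
\[
\sX:=\sS/\Delta,\qquad S:=\sS_\bF,\qquad X=X(L,K):=\sX_\bF=S/\Delta.
\]
The last equality holds because $p\nmid|\Delta|$. The generic fiber of $\sX$ is the Shimura variety of $\SO(L_\bQ)$ at level $\SO(L\otimes\bZ_p)K$.

Let $\sD$ be the bounded symmetric domain of $\SO(n,2)$, and let $\Theta$ be the Chern form of an invariant metric on $K_\sD$. It is a K\"ahler form. Each component of $\sS_\bC$ is a quotient $\Gamma_1\backslash\sD$, and it maps to a component $\Gamma\backslash\sD$ of $\sX_\bC$. Here $\Gamma_1\subseteq\Gamma$ are arithmetic lattices in the identity component of $\Aut(\sD)$, and $\Gamma_1$ is neat. We define $\vol(L,K)$ as the minimum of $\int_{\Gamma\backslash\sD}\Theta^n$ over the components.

The rest of this section and Section~\ref{sec:arakelov} use only that $p$ is odd and that $K_1$ is neat.

\subsection{The Kuga--Satake family}

The scheme $\sS$ carries the Kuga--Satake abelian scheme $A$, of dimension $g:=2^{n+1}$, with a polarization of degree prime to $p$. The induced map to the Siegel moduli space is finite and unramified; see \cite{Kis,MP2}. By \cite{MP3}, there is a smooth projective compactification $\overline\sS$ over $\bZ_{(p)}$ whose boundary $\partial$ is a relative normal crossing divisor. Moreover, $A$ extends to a semi-abelian scheme on $\overline\sS$, which is abelian exactly over $\sS$. Write $E:=(\Lie A)^\vee$. A power of $\det E$ is the pullback of an ample line bundle on the minimal compactification.

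Let $\omega$ be the tautological line bundle. On $\sS$, it is an isotropic line of endomorphisms of $H^1_{\mathrm{dR}}(A)$ whose kernel and image are both the Hodge subbundle; see \cite[Section 4]{MP2}. Using the polarization, this gives an isomorphism
\begin{equation}\label{eq:selfdual}
\Lie A\cong E\otimes\omega^{-1}.
\end{equation}
On $\overline\sS_\bQ$ we extend $\omega$ by Mumford's canonical extension. Then \eqref{eq:selfdual} holds there too, and $\omega^n\cong K_{\overline\sS_\bC}(\partial)$; see \cite{Mum}. The complement of $\sS\cup\overline\sS_\bQ$ has codimension at least $2$ in the regular scheme $\overline\sS$. So both $\omega$ and \eqref{eq:selfdual} extend uniquely to $\overline\sS$.

Let $C$ be a smooth projective connected curve over $k$. A point $x\in S(k(C))$ extends to a morphism $x\colon C\to\overline\sS$, and its \emph{height} is $\lambda(x):=\deg x^*\omega$. By \eqref{eq:selfdual},
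\begin{equation}\label{eq:height}
\deg x^*E=\tfrac g2\,\lambda(x).
\end{equation}
In particular, $\lambda(x)>0$ if $x$ is non-constant, that is, if $x\notin S(k)$.

\subsection{The ordinary locus}

As the reflex field is $\bQ$, the locus $S^\ord$ where $A$ is ordinary is open and dense in $S$; see \cite[Section 5.1]{vH}.

Write $L\otimes\bZ_p=\bZ_pu\oplus V\oplus\bZ_pu'$, where $u,u'$ is a hyperbolic pair and $V$ is its orthogonal complement. The lattice $V$ is self-dual of rank $n$. The Clifford algebra $\mathrm{Cl}$ of $L\otimes\bZ_p$ is the direct sum of $T:=u'\mathrm{Cl}$ and $uT=u\mathrm{Cl}$. We identify the second summand with $T$ via $u$. The module $T$ is free of rank $g$, and Clifford multiplication embeds $V$ in $\End(T)$ as a direct summand. The Levi subgroup of $G_{\bZ_p}$ preserving the two summands is
\[
M=\GSpin(V)\times\bG_m,
\]
where $(\gamma,z)$ acts on them by $\gamma$ and $z\gamma$, respectively. The part of $\Lie G$ sending the first summand to the second is $uV$, which becomes $V\subseteq\End(T)$.

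We use the following three facts.

\begin{enumerate}[label=(O\arabic*),leftmargin=*]
\item\label{O1} \emph{The Igusa variety} (see \cite{Ham,HK} and \cite[Section 6]{KS}). There is a pro-finite \'etale $M(\bZ_p)$-torsor $\Ig\to(S^\ord)^\perf$. It parametrizes the tensor-preserving isomorphisms
\[
(T\otimes\bQ_p/\bZ_p)\times(T\otimes\mu_{p^\infty})\cong A[p^\infty].
\]
The action of $M(\bZ_p)$ extends to an action of $M(\bQ_p)$ on the $\bF$-scheme $\Ig$, commuting with the prime-to-$p$ Hecke action. It is given by quasi-isogenies, as follows. For a point $y$ of $\Ig$ and lattices $T_1,T_2\subseteq T\otimes\bQ_p$, let $A_y(T_1,T_2)$ be the abelian scheme $p$-power quasi-isogenous to $A_y$ with \'etale lattice $T_1$ and multiplicative lattice $T_2$. Then $A_{y\cdot(\gamma,z)}=A_y(\gamma T,z\gamma T)$, with the trivialization induced by $(\gamma,z\gamma)$.

\item\label{O2} \emph{Serre--Tate parameters} (see \cite[Theorems 2.1 and 3.7.1]{Kat}). Let $x\in S^\ord(k[[t]])$, and let $y\in\Ig(k[[t]]^\perf)$ lift it. Let $U:=1+tk[[t]]$, written additively as a $\bZ_p$-module. The deformation $A_x$ is classified by an element $q\in\End(T)\otimes U$, viewed as a map from the \'etale to the multiplicative lattice. This element is functorial for homomorphisms. In the bases given by $y$, the Kodaira--Spencer map of $A_x$ is $d\log q$.

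\item\label{O3} \emph{Linearity} (see \cite{Noo,SZ} and \cite[Section 5]{vH}). We have $q\in V\otimes U$.
\end{enumerate}

The references state \ref{O3} over $\bF$: The completion of $S$ at an ordinary closed point is the subtorus $V\otimes\widehat\bG_m$ of the Serre--Tate torus. The case of general $k$ follows. Indeed, on the finite \'etale cover of $S^\ord$ that trivializes $T/p^j$, the extension class of $A[p^j]$ gives a torsor under $(\End(T)/V)\otimes\mu_{p^j}$. This torsor is trivial on the completions at closed points. It is then Zariski locally trivial, because a unit on a smooth variety that is a $p^j$-th power in a completed local ring is one in the local ring. So the image of $q$ in $(\End(T)/V)\otimes U$ is divisible by every $p^j$, and hence it is zero.

The map to the Siegel space is unramified, and the kernel of $d\log$ on $U$ is $pU$. Therefore
\begin{equation}\label{eq:dx}
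x\text{ is constant}\iff q=0,\qquad\qquad dx=0\iff q\in pV\otimes U.
\end{equation}

\begin{definition}\label{def:translate}
Let $x$ be a geometric point of $S^\ord$, and let $y$ be a lift to $\Ig$. For $m\in M(\bQ_p)$, let $x_m$ be the image of $y\cdot m$ in $S$. The points $x_m$ are the \emph{translates} of $x$.
\end{definition}

The set of translates does not depend on $y$, and being a translate is an equivalence relation.

\section{An Arakelov inequality up to translation}\label{sec:arakelov}

\begin{notation}\label{not:curve}
Let $F/F_0$ be a finite Galois extension of function fields of curves over $k$, and let $C$ be the smooth projective curve with function field $F$. Let $x\in S^\ord(F)$ be non-constant. We assume that for every $\sigma\in\Aut(\oF/F_0)$, we are given $\delta_\sigma\in G(\bA_f^p)$ normalizing $K_1$ such that
\[
\sigma x=x\cdot\delta_\sigma,
\]
with $\delta_\sigma=1$ if $\sigma$ is trivial on $F$. This is no condition if $F=F_0$. Let $\Sigma_\infty\subseteq C$ be the set of points of bad reduction of $A_x$, and set
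\[
\kappa:=2g(C)-2+|\Sigma_\infty|.
\]
A translate $x'$ of $x$ is \emph{admissible} if $x'\in S(F)$, $dx'\neq0$, and $\sigma x'=x'\cdot\delta_\sigma$ for all $\sigma$. Since good reduction is invariant under isogeny, all admissible translates have the same $\Sigma_\infty$.
\end{notation}

\subsection{Degrees and isogenies}

Let $B$ be an abelian variety over $\oF$. It has a semi-abelian model over a finite cover $C'$ of $C$, and we also write $\Lie B$ for the resulting vector bundle. After enlarging $C'$, a subspace of the Lie algebra extends uniquely to a subbundle. We divide all degrees by $\deg(C'/C)$, so that they do not depend on $C'$. Set $h(B):=-\deg\Lie B$. The following facts are known; compare \cite{Ros,Yua,GLP}.

\begin{lemma}\label{lem:degrees}\leavevmode
\begin{enumerate}[\rm(1)]
\item If $B\to B'$ is an \'etale isogeny, then $h(B')\leq h(B)$.
\item Let $B_1$ be the quotient of $B$ by a subgroup scheme of height one with Lie algebra $\fh$. Then there is an exact sequence of vector bundles
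\[
0\longrightarrow\Lie B/\fh\longrightarrow\Lie B_1\longrightarrow\Fr^*\fh\longrightarrow0.
\]
In particular, $h(B_1)=h(B)-(p-1)\deg\fh$.
\item If $B$ is ordinary, then $(\Lie B)^\vee$ is nef.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The isogeny extends to the semi-abelian models. It gives a map $\Lie B\to\Lie B'$ that is generically an isomorphism.

(2) The subbundle $\fh$ is stable under the $p$-th power map. So it is the Lie algebra of a finite flat subgroup scheme $H$ of height one of the model $\mathcal B$, and $\mathcal B/H$ is the semi-abelian model of $B_1$. The relative Frobenius factors as $\mathcal B\to\mathcal B/H\to\mathcal B^{(p)}$. The kernel of the second arrow has Lie algebra $\Lie B/\fh$. Hence the image of $\Lie B_1$ in $\Fr^*\Lie B$ is a subbundle of the same rank as $\fh$. This subbundle maps to zero in $\Fr^*\Lie B_1$, because $\mathcal B/H\to\mathcal B^{(p)}\to(\mathcal B/H)^{(p)}$ is the Frobenius. So it equals $\Fr^*\fh$.

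(3) This is \cite[Theorem 1.2]{Ros}. We recall a proof. Put $E_B:=(\Lie B)^\vee$. The Verschiebung gives maps $E_B\to\Fr^{j,*}E_B$ that are generically isomorphisms. Hence there is a line bundle $N$ such that $\Fr^{j,*}E_B\otimes N$ is generically globally generated, and therefore nef, for all $j$. Now let $j$ go to infinity.
\end{proof}

\subsection{Admissible translates}\label{ssec:admissible}

Choose a closed point of $C$ that maps into $S^\ord$, and a local parameter $t\in F$ at it. Lift $x$ to $y\in\Ig(k[[t]]^\perf)$, and let $q\in V\otimes U$ be the Serre--Tate parameter. Since $\Ig\to S^\ord$ is integral, we may also regard $y$ as a point of $\Ig(\oF)$. For each $\sigma\in\Aut(\oF/F_0)$, there is a unique $m_\sigma=(\gamma_\sigma,z_\sigma)\in M(\bZ_p)$ such that
\begin{equation}\label{eq:cocycle}
\sigma y=y\cdot\delta_\sigma m_\sigma.
\end{equation}
Let $\Pi\subseteq\SO(V)$ be the subgroup generated by the images of the $\gamma_\sigma$.

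\begin{lemma}\label{lem:admissible}
Let $m=(\gamma,z)\in M(\bQ_p)$, and set $V':=\gamma V\gamma^{-1}$. Assume that $V'$ is $\Pi$-stable, and that $q$ lies in $zV'\otimes U$ but not in $pzV'\otimes U$. Then $x_m$ is admissible, and its Serre--Tate parameter with respect to $y\cdot m$ is $q':=z^{-1}\gamma^{-1}q\gamma$.
\end{lemma}

\begin{proof}
The element $\gamma^{-1}\gamma_\sigma\gamma$ preserves $V$, and its spinor similitude is a unit. As $V$ is self-dual, this element lies in $\GSpin(V)(\bZ_p)$. So $m^{-1}m_\sigma m\in M(\bZ_p)$. By \eqref{eq:cocycle},
\[
\sigma(y\cdot m)=(y\cdot m)\cdot\delta_\sigma\,(m^{-1}m_\sigma m),
\]
and hence $\sigma x_m=x_m\cdot\delta_\sigma$. In particular, $x_m$ is fixed by $\Aut(\oF/F)$. So $x_m\in S(F^{1/p^i})$ for some $i\geq0$, which we take to be minimal.

By \ref{O1} and the functoriality in \ref{O2}, the Serre--Tate parameter of $x_m$ over $k[[t^{1/p^i}]]$ is $q'$. By assumption, $q'\in V\otimes U$. If $i>0$, then the elements of $U$ are $p$-th powers in $k[[t^{1/p^i}]]$. By \eqref{eq:dx}, the differential of $x_m$ over $F^{1/p^i}$ then vanishes. This means that $x_m\in S(F^{1/p^{i-1}})$, contrary to the choice of $i$. So $i=0$. Finally, $dx_m\neq0$ because $q'\notin pV\otimes U$.
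\end{proof}

Suppose now that $dx\neq0$. The point $y$ identifies $\Lie A_x$ with $T\otimes\oF$. By \ref{O2} and \ref{O3}, the Kodaira--Spencer map along $\partial/\partial t$ is Clifford multiplication by the non-zero vector
\[
\xi:=\frac{d\log q}{dt}\in V\otimes\oF.
\]
Its coordinates lie in $\oF$ because the Kodaira--Spencer map and $y$ are both defined over $\oF$. We set
\[
\fh(x):=\xi\,(T\otimes\oF)\subseteq\Lie A_x,\qquad b(x):=-\deg\fh(x).
\]
If $\xi$ is not isotropic, it is invertible in the Clifford algebra, and $\fh(x)=\Lie A_x$. If $\xi$ is isotropic, it belongs to a hyperbolic pair. In that case $\fh(x)$ is also the kernel of $\xi$, and its rank is $g/2$.

\begin{lemma}\label{lem:KS}
Assume that $dx\neq0$.
\begin{enumerate}[\rm(1)]
\item We have $0\leq2b(x)\leq\kappa\cdot\rk\fh(x)$. In particular, $\kappa\geq0$.
\item If the line $\oF\xi$ comes from a line in $V/pV$, then that line is $\Pi$-stable.
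\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first inequality follows from Lemma~\ref{lem:degrees}(3). Via the polarization, the Kodaira--Spencer map is a symmetric map
\[
x^*E\longrightarrow x^*E^\vee\otimes\Omega^1_C(\Sigma_\infty);
\]
see \cite[Section III.9]{FC}. Its generic image is $\fh(x)\otimes\Omega^1_C$, so by symmetry its kernel is the annihilator of $\fh(x)$. It therefore induces a generic isomorphism $\fh(x)^\vee\to\fh(x)\otimes\Omega^1_C(\Sigma_\infty)$. Now compare degrees.

(2) To any point $\tilde y\in\Ig(\oF)$ lying over an $F$-point of $S$ with non-zero differential, attach the line $\Lambda(\tilde y)\subseteq\End(T)\otimes\oF$ spanned by the Kodaira--Spencer map. This line does not depend on the choice of a non-zero derivation of $F/k$. It is unchanged by prime-to-$p$ quasi-isogenies, and $\Lambda(\sigma y)=\sigma\Lambda(y)$. Thus \eqref{eq:cocycle} gives $\sigma\Lambda(y)=\gamma_\sigma^{-1}\Lambda(y)\gamma_\sigma$. If $\Lambda(y)$ is defined over $\bF_p$, the left side equals $\Lambda(y)$.
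\end{proof}

\subsection{Translates of minimal height}

\begin{theorem}\label{thm:arakelov}
In the situation of Notation~\ref{not:curve}, the point $x$ has an admissible translate. Every admissible translate $x'$ of minimal height satisfies
\[
\lambda(x')\leq(p+1)\kappa.
\]
\end{theorem}

\begin{proof}
\leavevmode

\step{0}{Setup.}
By \eqref{eq:dx}, we have $q\neq0$. So there is a largest $j$ with $q\in p^jV\otimes U$. By Lemma~\ref{lem:admissible}, the translate $x_{(1,p^j)}$ is admissible. Heights of admissible translates are positive integers, so a minimal one exists.

We may thus assume that $x$ itself is admissible of minimal height. We use the notation of Section~\ref{ssec:admissible} for this $x$, and we abbreviate
\[
A:=A_x,\qquad\lambda:=\lambda(x),\qquad\fh:=\fh(x),\qquad b:=b(x).
\]
By \eqref{eq:height}, we have $h(A)=g\lambda/2$.

\step{1}{The case where $\xi$ is not isotropic.}
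Here $b=h(A)$ and $\rk\fh=g$, so Lemma~\ref{lem:KS}(1) gives $\lambda\leq\kappa$. From now on $\xi$ is isotropic. The same lemma then gives
\begin{equation}\label{eq:b}
b\leq g\kappa/4.
\end{equation}

\step{2}{The case where the line $\oF\xi$ is not defined over $\bF_p$.}
Let $\xi^{(p)}$ be obtained from $\xi$ by raising its coordinates to the $p$-th power. It is isotropic and not proportional to $\xi$. The $p$-th power map $\Fr^*\Lie A\to\Lie A$ fixes $T$, since $\Lie A=\Lie(T\otimes\mu_p)$ over $\oF$. So it sends $\Fr^*\fh$ generically onto $\xi^{(p)}(T\otimes\oF)$. Consider the induced map of vector bundles
\[
\varphi\colon\Fr^*\fh\longrightarrow\Lie A/\fh.
\]
As $\fh=\ker\xi$, the rank $r$ of $\varphi$ is the rank of $\xi\xi^{(p)}$ on $T\otimes\oF$.

If $\xi$ and $\xi^{(p)}$ are not orthogonal, they span a hyperbolic plane, and $r=g/2$. If they are orthogonal, they span a maximal isotropic subspace of a non-degenerate subspace of dimension $4$. The Clifford algebra of the latter is the algebra of $4\times4$ matrices, and $\xi\xi^{(p)}$ has rank one in it. Then $r=g/4$. In both cases $r\geq g/4$.

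We bound the degree of the image $I$ of $\varphi$ from both sides. By Lemma~\ref{lem:degrees}(3), the subsheaf $\ker\varphi$ of $\Fr^*\Lie A$ has non-positive degree. Hence $\deg I\geq-pb$. By the same lemma and \eqref{eq:selfdual}, the bundle $\Lie A\otimes x^*\omega$ is nef. The cokernel of $\varphi$ is a quotient of $\Lie A$ of rank $g/2-r$, so its degree is at least $-(g/2-r)\lambda$. Therefore
\[
-pb\leq\deg I\leq\Bigl(b-\frac g2\lambda\Bigr)+\Bigl(\frac g2-r\Bigr)\lambda=b-r\lambda.
\]
Thus $g\lambda/4\leq r\lambda\leq(p+1)b$, and \eqref{eq:b} gives $\lambda\leq(p+1)\kappa$.

\step{3}{The neighboring lattice.}
In the remaining case, $\oF\xi$ comes from an isotropic line in $V/pV$. Lift a generator of this line to an isotropic vector $e\in V$. Choose an isotropic $f\in V$ with $ef+fe=1$, and write $V=\bZ_pe\oplus V_0\oplus\bZ_pf$, with $V_0$ orthogonal to $e$ and $f$. As $d\log q$ is proportional to $e$, we have
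\begin{equation}\label{eq:q}
q=e\otimes q_e+q_0+f\otimes q_f,\qquad q_e\notin pU,\quad q_0\in V_0\otimes pU,\quad q_f\in pU.
\end{equation}
Set $\gamma:=p^{-1}ef+fe\in\GSpin(V)(\bQ_p)$. On $T=eT\oplus fT$ it acts by $p^{-1}$ and $1$, respectively. We have
\[
T':=\gamma T=p^{-1}eT\oplus fT,\qquad V':=\gamma V\gamma^{-1}=p^{-1}\bZ_pe\oplus V_0\oplus p\bZ_pf,
\]
and
\begin{equation}\label{eq:q'}
\gamma^{-1}q\gamma=e\otimes pq_e+q_0+f\otimes p^{-1}q_f.
\end{equation}

The lattice $V'$ depends only on the line spanned by $e$ modulo $p$. Indeed, $V\cap V'$ consists of the vectors of $V$ orthogonal to $e$ modulo $p$. Its discriminant form is a hyperbolic plane over $\bF_p$, so $V$ and $V'$ are the only self-dual lattices containing it. By Lemma~\ref{lem:KS}(2), the lattice $V'$ is therefore $\Pi$-stable. Set $A':=A_y(T',T')$.

\step{4}{The case $q_f\in p^2U$.}
By \eqref{eq:q} and \eqref{eq:q'}, the element $\gamma^{-1}q\gamma$ is divisible by $p$ but not by $p^2$. So $x'':=x_{(\gamma,p)}$ is admissible by Lemma~\ref{lem:admissible}. Its abelian variety is $A'':=A_y(T',pT')$, and the quotient of $A''$ by the kernel of Frobenius is $A'$. By the minimality of $x$,
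\[
h(A')=p\,h(A'')\geq p\,h(A).
\]
On the other hand, consider the isogenies
\[
A=A_y(T,T)\longrightarrow A_y(T,T')\longrightarrow A_y(T',T')=A'.
\]
The kernel of the first is $eT\otimes\mu_p$, which has height one and Lie algebra $\fh$. The second is \'etale. By Lemma~\ref{lem:degrees}(1) and (2),
\[
h(A')\leq h(A)+(p-1)b.
\]
The two inequalities give $h(A)\leq b$. By \eqref{eq:b}, we obtain $\lambda\leq\kappa/2$.

\step{5}{The case $q_f\notin p^2U$.}
Now $x':=x_{(\gamma,1)}$ is admissible by Lemma~\ref{lem:admissible}, and its abelian variety is $A'$. By \eqref{eq:q'}, its tangent direction is $f$. Hence $\fh':=\fh(x')$ is the summand $fT\otimes\oF$ of $\Lie A'=T'\otimes\oF$. Applying Lemma~\ref{lem:KS}(1) to $x'$ gives
\begin{equation}\label{eq:b'}
b':=-\deg\fh'\leq g\kappa/4.
\end{equation}
Consider the isogenies
\[
A'=A_y(T',T')\longrightarrow B:=A_y(T',p^{-1}T)\longrightarrow A_y(p^{-1}T,p^{-1}T)\cong A.
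\]
The kernel of the first has height one and Lie algebra $\fh'$. The second is \'etale, so $\Lie B\to\Lie A$ is generically an isomorphism. The composite $\Lie A'\to\Lie A$ is induced by $T'\subseteq p^{-1}T$, so its generic image is $\fh$. Passing to the quotients by the images of $\Lie A'$ and using Lemma~\ref{lem:degrees}(2), we obtain a generic isomorphism
\[
\Fr^*\fh'\longrightarrow\Lie A/\fh.
\]
Comparing degrees gives $h(A)\leq b+pb'$. By \eqref{eq:b} and \eqref{eq:b'}, we obtain $\lambda\leq(p+1)\kappa/2$.

\medskip
Since $\kappa\geq0$, the asserted inequality holds in all cases.
\end{proof}

Theorem~\ref{thm:arakelov_intro} is the case $F=F_0$.

\section{Modular forms of large multiplicity}\label{sec:forms}

We return to the assumptions of Section~\ref{ssec:shimura}, and we set
\[
\sW:=\partial\ \cup\bigcup_{1\neq\delta\in\Delta}\sS^\delta.
\]
This is a closed subset of $\overline\sS$. Its generic fiber is dense in it, because $\partial$ and the $\sS^\delta$ are flat over $\bZ_{(p)}$.

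\subsection{A bigness criterion}

The following lemma is a variant of the algebraic Morse inequality of Siu and Demailly, with the usual proof.

\begin{lemma}\label{lem:big}
Let $Y$ be a smooth complex projective variety of dimension $n$. Let $H$ and $P$ be semi-ample divisors on $Y$ such that $Z:=H-P$ is effective, and let $t>0$ be an integer. If
\[
nt(1+t)^{n-1}\,(H^n-P^n)<H^n,
\]
then $H-tZ$ is big.
\end{lemma}

\begin{proof}
Multiplying $H$, $P$ and $Z$ by a common integer, we may assume that $H$ and $P$ are base-point free. For $0\leq i<tj$, the difference of $j(H+tP)$ and $jH-iZ$ is $iH+(tj-i)P$. It has a section that vanishes at no associated point of the scheme $Z$. So $h^0(Z,jH-iZ)\leq h^0(Z,j(H+tP))$. Restricting successively to $Z$, we obtain
\[
h^0\bigl(j(H-tZ)\bigr)\geq h^0(jH)-tj\,h^0\bigl(Z,j(H+tP)\bigr).
\]
By asymptotic Riemann--Roch for nef divisors, the right side equals
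\[
\frac{j^n}{n!}\Bigl(H^n-nt\,Z\cdot(H+tP)^{n-1}\Bigr)+O(j^{n-1}).
\]
The numbers $Z\cdot H^iP^{n-1-i}$, for $0\leq i\leq n-1$, are non-negative, and their sum is $H^n-P^n$. Hence $Z\cdot(H+tP)^{n-1}\leq(1+t)^{n-1}(H^n-P^n)$, and the leading coefficient above is positive.
\end{proof}

\subsection{Jacobians of cusp forms}

Let $\Gamma\subseteq\Aut(\sD)$ be an arithmetic lattice or the trivial group. Let $\sH_\Gamma$ be the Hilbert space of $\Gamma$-invariant holomorphic sections of $K_\sD^2$ that are square integrable on $\Gamma\backslash\sD$. Let $(f_i)$ be an orthonormal basis, and let $B_\Gamma(z,z')=\sum_if_i(z)\overline{f_i(z')}$ be the reproducing kernel. We write $B$ for the kernel of the trivial group.

In the Harish-Chandra realization of $\sD$, the section $B(\cdot,0)$ is a constant multiple of $(dz_1\wedge\dots\wedge dz_n)^2$. So $|B(\cdot,0)|\,\Theta^n$ is a constant multiple of the Lebesgue measure, and $B(\cdot,0)$ is integrable. For a lattice $\Gamma$, the space $\sH_\Gamma$ is then the space of cusp forms, and its kernel is the Poincar\'e series
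\begin{equation}\label{eq:poincare}
B_\Gamma(\cdot,z')=\sum_{\gamma\in\Gamma}\gamma^*B(\cdot,z');
\end{equation}
see the lectures of Godement and Satake in \cite{Car}.

Put $\partial_0:=\mathrm{id}$ and $\partial_a:=\partial/\partial z_a$ for $1\leq a\leq n$. For a set $I$ of $n+1$ indices, the Jacobian
\[
J_I:=\det\bigl(\partial_af_i\bigr)_{0\leq a\leq n,\ i\in I}
\]
is a $\Gamma$-invariant section of $K_\sD^{2n+3}$. By the Cauchy--Binet formula,
\begin{equation}\label{eq:rho}
\rho_\Gamma(z):=\sum_IJ_I(z)\overline{J_I(z)}=\det\bigl(\partial_a\overline{\partial'_c}\,B_\Gamma(z,z')\bigr)_{0\leq a,c\leq n}\Big|_{z'=z}.
\end{equation}
Where $\rho_\Gamma>0$, the form $\Omega_\Gamma:=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial\log\rho_\Gamma$ is semi-positive and independent of the coordinates. It is the pullback of the Fubini--Study form by the map given by the $J_I$.

Call $z\in\sD$ \emph{$R$-thick} if $\operatorname{dist}(z,\gamma z)\geq R$ for all $1\neq\gamma\in\Gamma$. The next lemma is the standard comparison of kernels at points of large injectivity radius.

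\begin{lemma}\label{lem:thick}
For every $\eta>0$, there is an $R>0$, independent of $\Gamma$, such that at every $R$-thick point we have $\rho_\Gamma>0$ and $\Omega_\Gamma\geq(1-\eta)(2n+3)\Theta$.
\end{lemma}

\begin{proof}
For the trivial group, $\sH_\Gamma$ contains the polynomials, so $\rho_\Gamma>0$. By invariance, $\Omega_\Gamma=(2n+3)\Theta$ in this case.

In general, by homogeneity, we may assume that the thick point is $0$. Let $R\geq4$, and let $z,z'$ have distance less than $1$ from $0$. The open unit balls around the points $\gamma z$ are disjoint. For $\gamma\neq1$, they have distance at least $R-3$ from $z'$. The mean value inequality on these balls gives
\[
\sum_{\gamma\neq1}|B(\gamma z,z')|\leq c\int_{\operatorname{dist}(\cdot,0)\geq R-3}|B(\cdot,0)|\,\Theta^n,
\]
where $c$ depends only on $\sD$. The right side tends to $0$ as $R\to\infty$. So by \eqref{eq:poincare}, the difference $B_\Gamma-B$ tends to $0$ on a fixed neighborhood of $(0,0)$, uniformly in $\Gamma$. It is holomorphic in $z$ and antiholomorphic in $z'$, so its derivatives at $(0,0)$ tend to $0$ as well. The lemma now follows from \eqref{eq:rho}.
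\end{proof}

\subsection{Construction of the form}

We use the following case of \cite[Theorem 1.5]{ABB}. Let $(\Gamma^{(i)})$ be a sequence of pairwise non-conjugate lattices in a connected center-free simple Lie group of real rank at least $2$. Then, for every $R$, the proportion of the volume of the $i$-th locally symmetric orbifold occupied by the $R$-thick points tends to $1$. The lattices may be non-uniform and may have torsion. The theorem applies to the identity component of $\Aut(\sD)$ because $n\geq3$.

\begin{proposition}\label{prop:form}
For every integer $\mu>0$, there is a constant $v_0(n,\mu)$ with the following property. If $\vol(L,K)\geq v_0(n,\mu)$, then on each connected component of $\overline\sS_\bF$ there is a non-zero section $\Phi$ of $\omega^a$, for some $a>0$, that has multiplicity at least $\mu a$ at every point of $\sW$ on that component.
\end{proposition}

\begin{proof}
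Set $t:=\mu n(2n+3)$, and choose $0<\eta<1$ such that
\begin{equation}\label{eq:eta}
nt(1+t)^{n-1}\bigl(1-(1-\eta)^{n+1}\bigr)<1.
\end{equation}
Let $R$ be given by Lemma~\ref{lem:thick}. Lattices with different covolumes are not conjugate. So by the theorem just quoted, there is a $v_0$ such that the $R$-thick points occupy a proportion at least $1-\eta$ of $\Gamma\backslash\sD$ whenever the volume is at least $v_0$.

\step{1}{A linear system vanishing on $\sW_\bC$.}
Let $Y_0$ be a component of $\overline\sS_\bC$. Let $\Gamma_1\backslash\sD$ be its interior, lying over the component $\Gamma\backslash\sD$ of $\sX_\bC$. Set $\sL:=K_{Y_0}(\partial)\cong\omega^n$. The $f_i\in\sH_\Gamma$ are cusp forms, so they are sections of $\sL^2$ that vanish on $\partial$.

Near the boundary, compute $J_I$ using a frame of logarithmic vector fields. This shows that $J_I$ is a section of $\sL^{2n+3}$. It vanishes on $\partial$, because the row $(f_i)_{i\in I}$ does.

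A point of $\sW\cap Y_0$ in the interior is the image of a point $z\in\sD$ fixed by some $1\neq\gamma\in\Gamma$. The isometry $\gamma$ acts non-trivially on the tangent space at $z$. So it acts non-trivially on the $(n+1)$-dimensional space of $1$-jets of $K_\sD^2$ at $z$. The jets of the $f_i$ are $\gamma$-invariant, and hence they lie in a proper subspace. So all $J_I$ vanish at $z$.

\step{2}{The form over $\bC$.}
Let $\mathfrak a$ be the base ideal of the $J_I$. It is non-zero by Lemma~\ref{lem:thick}. Let $\pi\colon Y\to Y_0$ be a resolution with $\mathfrak a\mathcal O_Y=\mathcal O_Y(-Z)$. Then $H:=\pi^*\sL^{2n+3}$ is semi-ample, and $P:=H-Z$ is base-point free. By \cite{Mum},
\[
H^n=(2n+3)^n\int_{\Gamma_1\backslash\sD}\Theta^n.
\]
The number $P^n$ is the integral of $\Omega_\Gamma^n$ over the complement of the base locus. Keeping only the points that are $R$-thick for $\Gamma$, we obtain $P^n\geq(1-\eta)^{n+1}H^n$. By \eqref{eq:eta} and Lemma~\ref{lem:big}, the divisor $H-tZ$ is big.

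A non-zero section of $j(H-tZ)$ gives a section $\Phi$ of $\omega^a$ on $Y_0$, where $a=jn(2n+3)$. Locally it lies in the integral closure of $\mathfrak a^{jt}$. By Step 1, $\mathfrak a$ is contained in the maximal ideal of each point of $\sW\cap Y_0$. Powers of the maximal ideal of a regular local ring are integrally closed. Hence $\Phi$ has multiplicity at least $jt=\mu a$ at these points.

\step{3}{Reduction modulo $p$.}
Let $O\subseteq\bC$ be a strict henselization of $\bZ_{(p)}$, with residue field $\bF$. As $\overline\sS$ is smooth and proper, each connected component $\mathcal Y$ of $\overline\sS_O$ has geometrically integral fibers. The multiplicity condition says that the jet of order $\mu a-1$ vanishes on $\sW$. It is a linear condition defined over the fraction field of $O$. So by Step 2, it has a non-zero solution $\Phi$ on the generic fiber of $\mathcal Y$.

After multiplication by a power of $p$, the section $\Phi$ extends to $\mathcal Y$ and is non-zero on the special fiber. The zero locus of its relative jet of order $\mu a-1$ is closed, and it contains the generic fiber of $\sW_O\cap\mathcal Y$. So it contains the special fiber of $\sW_O\cap\mathcal Y$ too.
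\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:K3}}\label{sec:proof}

\subsection{Lemmas}

\begin{lemma}\label{lem:generic}
If a geometric point $x$ of $S^\ord$ lies over a generic point of $S$, then so do all its translates.
\end{lemma}

\begin{proof}
The morphism $\Ig\to S^\ord$ is integral, and $M(\bQ_p)$ acts on $\Ig$ by automorphisms over $\bF$. So the images of $x$, $y$, $y\cdot m$ and $x_m$ have residue fields of the same transcendence degree over $\bF$. The generic points of $S$ are the points where this degree is $n$.
\end{proof}

\begin{lemma}\label{lem:hurwitz}
Let $C_0$ be a smooth projective connected curve over $k$, with function field $F_0$. Let $x_0\in X(F_0)$ be non-constant and lie over a generic point of $X$. Then there are a finite cover $C\to C_0$ of some degree $N$ and a non-constant $x'\in S(k(C))$, lying over a generic point of $S$, such that
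\[
\lambda(x')\leq(p+1)\Bigl(N\bigl(2g(C_0)-2\bigr)+\tau|\Sigma|\Bigr),
\]
where $\Sigma\subseteq C$ is the finite set of points that $x'$ maps into $\sW$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Delta}, the map $S\to X$ is a $\Delta$-torsor over a dense open set. Choose a lift $x$ of $x_0$ to the separable closure of $F_0$, and let $F=k(C)$ be its field of definition over $F_0$. Then $F/F_0$ is Galois, and the relation $\sigma x=x\cdot\delta_\sigma$ identifies its Galois group with a subgroup of $\Delta$. The point $x$ is generic, so it is ordinary. After lifting the $\delta_\sigma$ to $\widetilde K$, we are in the situation of Notation~\ref{not:curve}. Let $x'$ be an admissible translate of minimal height. It is generic by Lemma~\ref{lem:generic}.

The set $\Sigma$ contains $\Sigma_\infty$. It also contains every ramification point $c$ of $C\to C_0$. Indeed, $c$ is fixed by some non-trivial $\sigma$ in the Galois group. If $x'(c)$ is not in the boundary, then the relation $\sigma x'=x'\cdot\delta_\sigma$ shows that $x'(c)$ is fixed by the non-trivial element $\delta_\sigma$ of $\Delta$.

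As $p\nmid|\Delta|$, the cover is tame and its inertia groups are cyclic. Their orders are at most $\tau$ by Lemma~\ref{lem:Delta}. The Hurwitz formula gives
\[
\kappa\leq N\bigl(2g(C_0)-2\bigr)+(\tau-1)|\Sigma|+|\Sigma|.
\]
We conclude by Theorem~\ref{thm:arakelov}.
\end{proof}

\subsection{The proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\mu:=2(p+1)\tau$ and $v(n,p):=v_0(n,\mu)$. Suppose that $\vol(L,K)\geq v(n,p)$, and that a component of $X$ is covered by curves of genus at most $1$. Let $C_0$ be the geometric generic fiber of a covering family, and let $k$ be its ground field. The generic point of $C_0$ gives a point $x_0$ as in Lemma~\ref{lem:hurwitz}. Since $g(C_0)\leq1$, that lemma yields a curve $C$ and a point $x'$ with
\[
0<\lambda(x')\leq(p+1)\tau|\Sigma|.
\]

Let $\Phi$ be the section of $\omega^a$ given by Proposition~\ref{prop:form} on the component of $\overline\sS_\bF$ that contains $x'$. It is defined over $\bF$, and $x'$ lies over the generic point of this component. So the pullback of $\Phi$ to $C$ is non-zero. It vanishes to order at least $\mu a$ at each point of $\Sigma$. Hence
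\[
\lambda(x')\geq\mu|\Sigma|=2(p+1)\tau|\Sigma|.
\]
Together, the two displays give $0<\lambda(x')\leq\lambda(x')/2$, which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:K3}]
(1) Let $L_d$ be the primitive cohomology lattice of a K3 surface of degree $2d$, with the sign chosen so that its signature is $(19,2)$. Its discriminant is $2d$ up to sign. We take $K=\SO(L_d\otimes\widehat\bZ^p)$. The lattice $L_d$ has odd rank and contains a hyperbolic plane. Hence $\sX_\bC$ is connected and equal to $\mathrm O^+(L_d)\backslash\sD$. By the volume formula of \cite{GHS2},
\[
\vol(L_d,K)\geq c\,d^{10}\,2^{-\rho(d)}\geq c\,d^9,
\]
where $c>0$ is absolute and $\rho(d)$ is the number of primes dividing $d$. So Theorem~\ref{thm:main} applies to $X$ for $p\geq23$ and for all large $d$ prime to $p$.

By \cite{MP1}, the period map extends to an \'etale morphism over $\bZ_{(p)}$ from the orientation double cover of the moduli stack of polarized K3 surfaces to the canonical model of the Shimura variety of $\SO(L_d)$, at the level of the discriminant kernel. Compose it with the natural quasi-finite map to $\sX$. Over $\bC$, the composite sends a polarized surface to its period in $\mathrm O^+(L_d)\backslash\sD$, which does not depend on the orientation. The source is smooth over $\bZ_{(p)}$ and $\sX$ is separated, so the composite is invariant under the covering involution over $\bZ_{(p)}$ as well.

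We thus obtain a quasi-finite morphism $\mathsf M_{2d,\bF}\to X$. Both spaces have dimension $19$, so it dominates a component of $X$. A covering of $\mathsf M_{2d,\bF}$ by curves of genus at most $1$ would give one of this component, contrary to Theorem~\ref{thm:main}.

(2) The group $\mathrm{GSp}_4$ is the group $\GSpin$ of a split quadratic space of signature $(3,2)$. For $p\nmid d$, the moduli space of $(1,d)$-polarized abelian surfaces is the canonical model of its Shimura variety at the paramodular level $d$. Let $K$ be the image of the prime-to-$p$ paramodular group in the special orthogonal group, and let $L$ be a $K$-stable lattice that is self-dual at $p$. The paramodular group contains the scalars $(\widehat\bZ^p)^\times$, so the coarse moduli space over $\bF$ is $X(L,K)$. Its volume is at least a constant times $d^2$; see \cite{GHS2}. Now apply Theorem~\ref{thm:main} with $n=3$.
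\end{proof}

\end{document}
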